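\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{property}{Property}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\be}{\boldsymbol\epsilon}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\T}{^{\rm T}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{An oracle phase transition for model selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
When the sample size, the number of covariates and the size of the true model are of the same order, the lasso cannot select that model exactly, and its ability to screen it ends at the Donoho--Tanner curve. Message passing goes beyond that curve. Its guarantees, however, require coefficients of controlled magnitude, and they do not give exact recovery.

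For Gaussian designs, we construct a polynomial-time estimator that is as accurate as message passing run by an oracle who knows the histogram of the coefficients. This holds for every coefficient vector and every noise level, with no condition on sparsity, moments or dynamic range. Thresholding leave-one-out correlations at a null quantile then controls the familywise error rate in the strong sense, in finite samples. Below the oracle's phase transition, the rule selects the exact model as soon as the signal strength permits it in the minimax sense, with the sharp constant.

\bigskip
{\footnotesize Keywords: Compressed sensing, empirical Bayes, message passing, phase transition, thresholding, variable selection.}
\end{quote}

\section{Introduction}

In many regression problems the covariates outnumber the observations, and the aim is to find which of them matter. The benchmark for this task is the linear model
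\begin{equation}\label{eq:model}
\bv Y=X\bb^*+\sigma\be,\qquad \be\sim{\rm N}(\bv 0,I_N),
\end{equation}
where the $N\times P$ matrix $X$ has independent ${\rm N}(0,1)$ entries and is independent of $\be$. Both $\sigma\ge0$ and the deterministic vector $\bb^*$ are unknown. The model to be selected is $\cS^*:=\{j:\beta_j^*\ne0\}$, of cardinality $s^*$. In asymptotic statements,
\[
N/P\to\delta\in(0,1)\qquad\text{and, for sparse vectors,}\qquad s^*/P\to q .
\]

\citet{QUT} tune the lasso at a quantile of its behaviour under the null model $\bb^*=\bv 0$. This \emph{quantile universal threshold} controls the familywise error rate in the weak sense. In simulations of \eqref{eq:model}, they observe a phase transition for the screening property $\hat\cS\supseteq\cS^*$, close to that of a lasso tuned by an oracle. Their work leads to the question of whether one efficient rule, told nothing about $\bb^*$ or $\sigma$, can:
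\begin{enumerate}[label={(\roman*)}]
\item control the familywise error rate for every $\bb^*$;
\item select $\cS^*$ exactly, at the lowest possible signal strength;
\item match the phase transition of an oracle who chooses the whole shrinkage rule, and not only a threshold, from the histogram of $\bb^*$.
\end{enumerate}

We show that it can. The main result is an oracle inequality that holds for all $\bb^*\in\mathbb R^P$ and all $\sigma\ge0$. It gives each signal its own critical sampling rate $\delta^*$. This rate is always smaller than the Donoho--Tanner rate, and for some signals it equals $q$.

Section~\ref{sec:review} reviews existing guarantees. Section~\ref{sec:oracle} introduces the oracle noise level and states the oracle inequality. Section~\ref{sec:qut} turns it into a selection rule and derives the phase transition. The estimator is described in Section~\ref{sec:estimator}. All proofs are in the appendix.

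\section{Review of recovery guarantees}\label{sec:review}

{\bf Convex methods}. When $\sigma=0$, basis pursuit recovers $\bb^*$ exactly if $\delta$ exceeds a critical value $\delta_1(q)$, and fails if $\delta<\delta_1(q)$ \citep{DT,ALMT}. The magnitudes of the coefficients play no role. With noise, the lasso needs about $2s^*\log(P-s^*)$ observations to select $\cS^*$ \citep{Wainwright}, which rules out $q>0$. For i.i.d.\ coefficients and $\delta<\delta_1(q)$, it misses a positive fraction of $\cS^*$ all along its path \citep{SBC}. Detecting part of the support and then penalizing it less helps empirically \citep{WangYin}, and provably for certain laws of the coefficients \citep{KXAH}.

\bigskip\noindent
{\bf Message passing}. Approximate message passing (AMP) reduces \eqref{eq:model} to a sequence of scalar denoising problems \citep{DMM}. Their noise levels follow a recursion called state evolution \citep{BM,RV,BMN}. \citet{DJM} identify the phase transition of AMP with the minimax risk of its denoiser. Their notion of success is a small mean squared error after a fixed number of iterations.

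If the coefficients are i.i.d.\ from a known law, AMP with the Bayes denoiser is optimal among first order methods \citep{CMW}, and it is conjectured to be optimal among polynomial-time methods. The idea of learning the denoiser from the data appears in \citet{MMB}, \citet{KRFU}, \citet{GuoDavies} and \citet{MZB}; see \citet{FSWW} for estimation of the prior itself.

The AMP guarantees above concern coefficients drawn from, or converging to, a law with bounded moments. This matters, because a fixed number of iterations reduces the initial error only by a fixed factor. In the sequence model, by contrast, empirical Bayes rules mimic an oracle for deterministic means \citep{JiangZhang}. Theorem~\ref{thm:oracle} is a result of that kind for regression.

\bigskip\noindent
{\bf Exact selection}. In the sequence model, the critical signal strength is $\sqrt{2\log P}+\sqrt{2\log s^*}$ standard errors \citep{BNST}. In regression, the polynomial-time procedures of \citet{NT} and \citet{CLTZ} attain the optimal order when $N$ is a large multiple of $s^*\log(eP/s^*)$.

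\bigskip\noindent
{\bf Error control}. When the law of the design is known, the conditional randomization test is exact \citep{CFJL}. Its distilled version correlates one covariate with a residual computed without that covariate \citep{LKJR}. \citet{WangJanson} derive the power of this test with a lasso residual. We use the same test with a different residual.

\section{The oracle noise level}\label{sec:oracle}

Let $Z\sim{\rm N}(0,1)$. For a smooth compactly supported function $\psi$, the denoiser $v\mapsto v-\psi(v)$ has risk
\[
r_\psi(\mu):=\EE\{Z-\psi(\mu+Z)\}^2,\qquad r_\psi(\pm\infty):=1 .
\]
This function is continuous and positive on $[-\infty,\infty]$. For a law $F$ on $[-\infty,\infty]$, put
\[
m(F):=\inf_\psi\int r_\psi\,dF .
\]
If $F$ is carried by $\mathbb R$, then $\psi$ can approximate $\EE(Z\mid\mu+Z)$ in mean square, so $m(F)$ is the Bayes risk of the prior $F$. Mass at infinity contributes one per unit of mass.

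Fix a sequence $\psi_1,\psi_2,\ldots$ that is dense, in the supremum norm, among such functions. Then $m(F)=\inf_i\int r_{\psi_i}\,dF$.

\begin{definition}\label{def:tau}
Let $K\ge2$ be an integer and $R_K(\boldsymbol\mu):=\min_{i\le K}\sum_jr_{\psi_i}(\mu_j)$. The \emph{oracle noise level} of order $K$ is
\[
\tau_K(\bb,\sigma):=\inf\Big\{u>0:\ \frac{\sigma^2}{\tau^2}+R_K(\bb/\tau)\le\Big(1-\frac1K\Big)N\ \text{ for all }\tau\ge u\Big\},
\]
with $\inf\emptyset=\infty$.
\end{definition}

Apart from the margin $1/K$, this is the largest solution of $N\tau^2=\sigma^2+\tau^2R_K(\bb/\tau)$. It is therefore the level at which state evolution stops when an oracle picks the best denoiser for $\bb$ at each step. It is nonincreasing in $K$ and at least $\sigma/\sqrt N$.

Section~\ref{sec:estimator} constructs, from $(X,\bv Y)$ alone, an estimator $\hat\bb_K$ and a residual $\hat{\bv z}\in\mathbb R^N$. The construction uses linear programs, least squares fits and matrix--vector products, in a number that depends only on $K$.

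\begin{theorem}\label{thm:oracle}
For every $K\ge2$ there are $c>0$ and $N_0$ with the following property. Let $N_0\le N\le P\le KN$, let $\bb^*\in\mathbb R^P$ and $\sigma\ge0$ be arbitrary, and write $\tau_K=\tau_K(\bb^*,\sigma)$. With probability at least $1-e^{-cN}$,
\begin{equation}\label{eq:oracle}
\sigma^2+\|\hat\bb_K-\bb^*\|_2^2\le N\tau_K^2
\end{equation}
and, if $\sigma>0$,
\begin{equation}\label{eq:corr}
\frac{\be\T\hat{\bv z}}{\|\hat{\bv z}\|_2}\ge\frac{\sigma}{\tau_K}-\frac{\sqrt N}{K^2}.
\end{equation}
\end{theorem}

To evaluate $\tau_K$, consider a sequence of problems indexed by $P$. Convergence of laws always means weak convergence on the compact set $[-\infty,\infty]$.

\begin{lemma}\label{lem:limit}
Let $u_P\ge0$. Assume that $w+m(F)<\delta$ whenever, along a subsequence and for some $\tau_P>u_P$, the ratio $\sigma^2/(P\tau_P^2)$ tends to $w\in[0,\infty]$ and the empirical law of $\bb^*/\tau_P$ tends to $F$. Then there is $K$ such that $\tau_K\le u_P$ for all large $P$.
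\end{lemma}

\begin{definition}\label{def:delta}
The \emph{oracle rate} $\delta^*$ of a sequence of coefficient vectors is the supremum of $m(F)$ over all subsequential limits $F$ of the empirical laws of $\bb^*/\tau_P$, where the scales $\tau_P>0$ are arbitrary.
\end{definition}

Write $F_u$ for the law of $\mu/u$ when $\mu\sim F$. The oracle rate can be described in the following cases, where $s^*/P\to q\in(0,1)$.

\bigskip\noindent
{\bf Arbitrary sparse vectors}. Very small scales send all nonzero entries to infinity, and every limit has $F(\{0\})\ge1-q$. Hence
\[
q\le\delta^*\le M(q):=\sup\{m(F):F(\{0\})\ge1-q\}.
\]
Mass at infinity can be imitated by a widely spread component, so $M(q)$ is the minimax denoising risk of \citet{DJM}. They show that $M(q)<\delta_1(q)$.

\bigskip\noindent
{\bf Converging histograms}. Suppose that, after rescaling, the empirical law of $\bb^*$ tends to a law $F$ on $\mathbb R$ with $F(\{0\})=1-q$. The possible limits are the laws $F_u$, the point mass at zero, and a law with mass $1-q$ at zero and $q$ at infinity. Thus $\delta^*=\max\{q,\sup_um(F_u)\}$.

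\bigskip\noindent
{\bf Equal coefficients}. Suppose all nonzero entries are equal, as in the experiment of \citet{QUT}. Projection on the segment between the two atoms of $F_u$ has risk at most $1/2$, so $\delta^*\le\max\{q,1/2\}$. For every $\delta>1/2$, the transition therefore occurs only when $s^*/N$ reaches one. For basis pursuit at $\delta=1/2$, it occurs at $s^*/N\approx0.39$.

\bigskip\noindent
{\bf Widely spread coefficients}. Suppose the intervals $[x,2x]$ contain $o(P)$ of the magnitudes $|\beta_j^*|$, uniformly in $x>0$. Every limit is then carried by $\{0,\pm\infty\}$, so $\delta^*=q$.

\bigskip
Theorem~\ref{thm:oracle} and Lemma~\ref{lem:limit} have two immediate consequences.

\begin{property}\label{pr:stable}
Assume $\delta>\delta^*$ and let $C>\delta^*/(\delta-\delta^*)$. For any sequence of noise levels and all large $K$,
\[
\PP\big(\|\hat\bb_K-\bb^*\|_2^2\le C\sigma^2\big)\to1 .
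\]
In particular, recovery is exact when $\sigma=0$.
\end{property}

\begin{property}\label{pr:bayes}
Assume $\sigma>0$ is fixed and the empirical law of $\sqrt N\bb^*$ tends to a law $F$ on $\mathbb R$, with no moment condition. Let
\[
u_*:=\sup\{u>0:\ \sigma^2+u^2m(F_u)/\delta\ge u^2\}.
\]
For every $\eta>0$ and all large $K$, we have $\PP(\|\hat\bb_K-\bb^*\|_2^2\le u_*^2-\sigma^2+\eta)\to1$.
\end{property}

The quantity $u_*^2-\sigma^2$ is the limiting error of AMP with the Bayes denoiser. For i.i.d.\ coefficients with finite variance, no first order method with a fixed number of iterations does better, even if it knows $F$ and $\sigma$ \citep[Theorem~1]{CMW}. If $\delta<\sup_um(F_u)$, then $u_*$ stays away from zero as $\sigma\to0$, so those methods cannot recover $\bb^*$ stably.

\section{The leave-one-out quantile threshold}\label{sec:qut}

\subsection{Thresholding under the null}

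For the square root lasso, the null-thresholding statistic of \citet{QUT} is $\|X\T\bv Y_0\|_\infty/\|\bv Y_0\|_2$, where $\bv Y_0$ is pure noise. Under our design it is the largest of $P$ independent variables distributed as $|Z|$. Let $\lambda$ solve $\PP(|Z|>\lambda)=\alpha/P$. This is the quantile universal threshold at level $1-(1-\alpha/P)^P\le\alpha$.

We keep this threshold, and replace $\bv Y_0$ by a residual that does not use the column $X_j$ being tested.

\begin{definition}\label{def:rule}
Let $\hat{\bv z}_j$ be the residual of the estimator of order $2K$, computed from $\bv Y$ and the columns other than $X_j$. The selected model is
\[
\hat\cS_K:=\{j:|T_j|>\lambda\},\qquad T_j:=X_j\T\hat{\bv z}_j/\|\hat{\bv z}_j\|_2 .
\]
\end{definition}

We set $T_j=0$ if $\hat{\bv z}_j=\bv 0$, and $\hat{\bv z}_j=\bv Y$ for sizes outside the range of Theorem~\ref{thm:oracle}.

\subsection{Properties of the rule}

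The rule is valid for every signal, and its power is governed by the oracle noise level.

\begin{theorem}\label{thm:rule}
\begin{enumerate}[label={(\roman*)}]
\item For all $N$, $P$, $\bb^*$ and $\sigma$, we have $\EE|\hat\cS_K\setminus\cS^*|\le\alpha$. Hence the familywise error rate and the false discovery rate are at most $\alpha$.
\item There are $c>0$ and $N_0$, depending only on $K$, with the following property. If $N_0\le N<P\le KN$, $\sigma>0$ and $\tau_K\le K\sigma/\sqrt N$, then for every $j$,
\[
\PP(j\notin\hat\cS_K)\le e^{-(\mu_j-\lambda)_+^2/2}+e^{-cN},
\]
where $\mu_j:=(1-1/K)\min\{|\beta_j^*|/\tau_K,\sqrt{N/(2K)}\}$.
\end{enumerate}
\end{theorem}

\subsection{Phase transition}

Assume $s^*\ge1$ and $\sigma>0$, and define
\[
b^*:=\sigma\,\frac{\sqrt{2\log P}+\sqrt{2\log s^*}}{\sqrt{N-s^*}} .
\]

\begin{theorem}\label{thm:exact}
Assume $s^*/P\to q$, $\delta>\delta^*$ and $\log(1/\alpha)=o(\log P)$. If $\min_{j\in\cS^*}|\beta_j^*|\ge(1+\eta)b^*$ for some $\eta>0$, then for all large $K$,
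\[
\PP(\hat\cS_K\supseteq\cS^*)\to1\qquad\text{and}\qquad\PP(\hat\cS_K=\cS^*)\ge1-\alpha-o(1).
\]
\end{theorem}

No upper bound on the coefficients is assumed. With $\alpha\to0$, selection is consistent.

The constant in $b^*$ cannot be lowered, even for the signals with the smallest oracle rate. Let $\mathcal B(b)$ be the set of vectors with exactly $s^*$ nonzero entries, all of magnitude at least $b$, such that no interval $[x,2x]$ with $x>0$ contains more than $s^*/\log P$ of the magnitudes. When $s^*/P\to q$, every sequence from these sets has $\delta^*=q$.

\begin{theorem}\label{thm:lower}
Assume $s^*/P\to q\in(0,\delta)$ and let $b=(1-\eta)b^*$ with $0<\eta<1$. For any selector $\hat\cS$, even one that uses $s^*$, $\sigma$ and $b$ and has unlimited computing time,
\[
\inf_{\bb^*\in\mathcal B(b)}\PP(\hat\cS=\cS^*)\to0 .
\]
\end{theorem}

\section{The estimator}\label{sec:estimator}

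\subsection{Implementation details}\label{sec:algo}

The estimator works in $L$ rounds and maintains a set $A$ of covariates, which is initially empty. It uses constants $\omega$, $H$, $L$ and $(t_\ell,D_\ell,J_\ell)_{\ell\le L}$. These depend only on $K$ and are fixed in Appendix~\ref{app:oracle}. Round $\ell$ has four steps.

\begin{enumerate}
\item {\bf Projection}. From $X_A$ alone, compute a matrix $U$ whose columns form an orthonormal basis of the orthogonal complement of the range of $X_A$. Split the rows of $(U\T X_{A^c},U\T\bv Y)$ into a block $(G_1,\bv y_1)$ of $n_1=\lfloor\omega N\rfloor$ rows and a block $(G,\bv y)$ of $n=N-|A|-n_1$ rows.

\item {\bf Basis pursuit}. Let $\bv x^0$ minimize $\|\bv x\|_1$ subject to $G_1\bv x=\bv y_1$.

\item {\bf Message passing}. Starting from $\bv z^0=\bv y-G\bv x^0$, perform $t_\ell$ iterations of
\begin{equation}\label{eq:amp}
\begin{aligned}
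\tau_{(i)}&=\|\bv z^i\|_2/n, & \bv u^i&=\bv x^i+G\T\bv z^i/n,\\
\bv x^{i+1}&=\bv u^i-\tau_{(i)}\psi(\bv u^i/\tau_{(i)}), & \bv z^{i+1}&=\bv y-G\bv x^{i+1}+d_i\bv z^i,
\end{aligned}
\end{equation}
where $d_i=n^{-1}\sum_j\{1-\psi'(u^i_j/\tau_{(i)})\}$. At each iteration, use the $\psi\in\{\psi_1,\ldots,\psi_K\}$ that minimizes $\tau_{(i+1)}$. Retain the iterate $(\bv x,\bv z,\tau)$ with the smallest $\tau_{(i)}$, $0\le i\le t_\ell$.

\item {\bf Thresholding}. Among the values $\theta'=2H(4H)^{k-1}D_\ell\tau$, $k=1,\ldots,J_\ell$, choose one for which the interval $(\theta'/(2H),2\theta']$ contains the fewest $|x_j|$. Add $\{j\notin A:|x_j|>\theta'\}$ to $A$.
\end{enumerate}

The procedure stops early if some $\tau_{(i)}$ is zero, in which case that iterate is retained, or if $|A|>(1-1/(2K))N$.

The output comes from the round with the smallest retained $\tau$, denoted $\hat\tau$, and from the set $A$ with which that round began. On $A^c$, the estimate $\hat\bb_K$ is $\bv x$. On $A$, it is the least squares fit of $\bv Y-X_{A^c}\bv x$ on $X_A$. The residual is $\hat{\bv z}=U(\bv 0\T,\bv z\T)\T$.

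Basis pursuit on a few rows brings the error down to the scale of an upper quantile of the remaining coefficients, however large the others are. Message passing then goes well below that scale, so a fixed fraction of the coefficients can be moved into $A$.

The difficulty is that $A$ depends on $X$, which is used again in the next round. Step 4 deals with this by cutting where there are few coefficients. It keeps $A$ so close to a deterministic nested family that a union bound applies, in the spirit of the description length arguments of \citet{Dwork}. It also separates the scales of successive rounds, so that projecting out $A$ costs no more than denoising it would.

The index $K$ can be removed by letting it grow. The constants in Theorems~\ref{thm:oracle} and~\ref{thm:rule} do not depend on $(\bb^*,\sigma)$, and $\tau_K$ is nonincreasing in $K$. We may therefore let $K=K_P\to\infty$ so slowly that these theorems apply with $e^{-cN}\le P^{-2}$, that $K_P\le\log P$, and that the number of linear programs, fits and products is polynomial in $P$. This single procedure satisfies Properties~\ref{pr:stable} and~\ref{pr:bayes} and Theorem~\ref{thm:exact}.

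\subsection{Conclusion}

A threshold calibrated under the null can control errors for every signal and still select the exact model at the minimax signal strength. It does so up to the oracle's phase transition, signal by signal.

The result has limits. The design is Gaussian with independent entries. The constants produced by the proof are far too large for practical use, and we report no simulations. Repeated values far above the noise level are not exploited, which is why $\delta^*\ge q$. Finally, we do not prove that every polynomial-time method fails when $q<\delta<\delta^*$. The lower bound that we quote covers first order methods only.

\appendix
\section{Proofs}

Norms are Euclidean for vectors and spectral for matrices, unless indicated otherwise.

\subsection{Proofs of Lemma~\ref{lem:limit} and Properties~\ref{pr:stable} and~\ref{pr:bayes}}

Suppose the conclusion of the lemma fails. Then for each $K$ there are $P_K\ge K$ and a scale $\tau>u_{P_K}$ at which the inequality of Definition~\ref{def:tau} is violated. Along a subsequence of $K$, the ratio $\sigma^2/(P_K\tau^2)$ tends to some $w$, and the empirical law of $\bb^*/\tau$ tends to some $F$. Dividing the violated inequality by $P_K$ gives $w+\int r_{\psi_i}\,dF\ge\delta$ for each fixed $i$. Hence $w+m(F)\ge\delta$, a contradiction.

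For Property~\ref{pr:stable}, take $u_P^2=(1+C)\sigma^2/N$. Then $w\le\delta/(1+C)<\delta-\delta^*$, so the lemma applies and \eqref{eq:oracle} concludes.

For Property~\ref{pr:bayes}, note that $m$ is upper semicontinuous and vanishes at the point mass at zero. Hence $u_*<\infty$. Take $u_P^2=(u_*^2+\eta)/N$. If $\sqrt N\tau_P\to u<\infty$, then $u>u_*$ and $w+m(F_u)=\delta\sigma^2/u^2+m(F_u)<\delta$. If $\sqrt N\tau_P\to\infty$, both terms vanish. The lemma and \eqref{eq:oracle} conclude again. \qed

\subsection{Uniform state evolution}

We need state evolution with exponentially small failure probability, uniformly over the signal and the starting point.

\begin{lemma}\label{lem:se}
Fix $K$, $t$, $\nu\in(0,1)$ and $\psi^{(0)},\ldots,\psi^{(t-1)}\in\{\psi_1,\ldots,\psi_K\}$. There are $c>0$ and $n_0$ with the following property. Let $n_0\le n\le p\le3K^2n$ and $\bv y=G\bv b+\sigma\be$, where the $n\times p$ matrix $G$ and the vector $\be$ have independent standard Gaussian entries. Let $\bv b$, $\bv x^0$ and $\sigma\ge0$ be deterministic, with $\sigma+\|\bv x^0-\bv b\|>0$. Run \eqref{eq:amp} with $\psi^{(i)}$ at iteration $i$. With probability at least $1-e^{-cn}$, all $\tau_{(i)}$ are positive and
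\begin{align}
(1+\nu)^{-1}\le\frac{\sigma^2+\|\bv x^i-\bv b\|^2}{n\tau_{(i)}^2}&\le1+\nu &&(i\le t),\label{eq:a}\\
\frac{\tau_{(i+1)}^2}{\tau_{(i)}^2}&\le\frac1n\Big\{\frac{\sigma^2}{\tau_{(i)}^2}+\sum_jr_{\psi^{(i)}}(b_j/\tau_{(i)})\Big\}+\nu &&(i<t),\label{eq:b}\\
\frac{\be\T\bv z^i}{\sqrt n\|\bv z^i\|}&\ge\frac{\sigma}{\sqrt n\,\tau_{(i)}}-\nu &&(i\le t).\label{eq:c}
\end{align}
\end{lemma}

\begin{proof}
By homogeneity, assume $\sigma^2+\|\bv x^0-\bv b\|^2=n$. Put $W=G/\sqrt n$, $\bv w=\sigma\be/\sqrt n$, $\bv e^i=\bv x^i-\bv b$, $\bv h^i=\bv u^i-\bv b$ and $\bv f^i=\bv z^i/\sqrt n$. Then $\tau_{(i)}=\|\bv f^i\|/\sqrt n$, $\bv f^0=\bv w-W\bv e^0$ and
\begin{gather*}
\bv h^i=\bv e^i+W\T\bv f^i,\qquad
\bv e^{i+1}=\bv h^i-\tau_{(i)}\psi^{(i)}\{(\bv b+\bv h^i)/\tau_{(i)}\},\\
\bv f^{i+1}=\bv w-W\bv e^{i+1}+d_i\bv f^i .
\end{gather*}

\emph{Stability.} Each $\psi$ is smooth and compactly supported. Hence, for $\tau$ in a compact subset of $(0,\infty)$, the maps $(v,\tau)\mapsto\tau\psi(v/\tau)$ and $(v,\tau)\mapsto\psi'(v/\tau)$ have bounded derivatives. The same holds for $\tau\mapsto r_\psi(b/\tau)$, uniformly in $b$.

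Consider inputs for which $\|W\|$, $\|\be\|/\sqrt n$ and $\|\bv e^0\|/\sqrt n$ are bounded and all $\tau_{(i)}$ are bounded away from zero. By induction on $i$, the iterates have norm $O(\sqrt n)$. Now perturb $W$ by at most $\xi$, and $\be$ and $\bv e^0$ by at most $\xi\sqrt n$, with $\xi$ small. By induction again, the iterates change by $O(\xi\sqrt n)$, and each side of \eqref{eq:a}--\eqref{eq:c} changes by $O(\xi)$. The constants do not depend on $\bv b$ or $n$.

\emph{Convergence in probability.} Take any sequence of problems with $n\to\infty$. Pass to a subsequence along which $p/n\to\pi_0$, $\sigma^2/n\to\sigma_0^2$ and the empirical law of $\bv b$ tends to $F$. Define
\[
\bar\tau_0=1,\qquad\bar\tau_{i+1}^2=\sigma_0^2+\pi_0\bar\tau_i^2\int r_{\psi^{(i)}}(\mu/\bar\tau_i)\,dF(\mu).
\]
The risks are bounded below and $\pi_0\ge1$. Thus $\bar\tau_i\ge2c_0$ for $i\le t$, where $c_0>0$ depends only on $K$ and $t$.

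Condition on $\be$, with $\|\be\|^2/n\to1$, and first use $\bar\tau_i$ in place of $\tau_{(i)}$ inside the denoisers. We obtain an iteration of the form treated by \citet[Theorem~1 and Corollary~2]{BMN}, with the maps $\bv v\mapsto\bv w-\bv v$ and $\bv h\mapsto\bv h-\bar\tau_i\psi^{(i)}\{(\bv b+\bv h)/\bar\tau_i\}$.

Their result assumes uniformly Lipschitz maps, convergence of the normalized norms and Gaussian inner products in their conditions (B3)--(B6), and positive limiting variances. It states that uniformly pseudo-Lipschitz functions of the iterates behave, in probability, as if $\bv w-\bv f^i$ and $\bv h^i$ were Gaussian vectors. These vectors have independent centred entries, with variances $\lim\|\bv e^i\|^2/n$ and $\lim\|\bv f^i\|^2/n$ respectively.

Our maps are uniformly Lipschitz. The required limits not involving $\bv e^0$ exist because the empirical law of $\bv b$ and $\|\bv w\|^2/n$ converge. The normalized inner products with $\bv e^0$ are bounded and equicontinuous in the Gaussian standard deviation, so they converge along a further subsequence. All limiting variances are positive, except possibly $\lim\|\bv e^0\|^2/n$. If that one vanishes, perturb $\bv e^0$ by $\xi\sqrt n$ and let $\xi\to0$ at the end, using stability.

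We obtain, in probability,
\[
\|\bv f^i\|^2/n\to\bar\tau_i^2,\qquad\sigma_0^2+\|\bv e^i\|^2/n\to\bar\tau_i^2,\qquad\be\T\bv f^i/n\to\sigma_0 .
\]
The first limit and the Lipschitz bounds above show, by induction on $i$, that the same limits hold when $\tau_{(i)}$ is used in the denoisers. Consequently \eqref{eq:a}--\eqref{eq:c} hold with $\nu/2$ in place of $\nu$, with probability tending to one.

\emph{Concentration.} Let $\mathcal G$ be the event that these inequalities hold with $\nu/2$, that $\min_i\tau_{(i)}\ge c_0$, that $\|W\|\le4K$ and that $\|\be\|\le2\sqrt n$. The sequence of problems was arbitrary, so $\PP(\mathcal G)\ge1/2$ for $n\ge n_0$, uniformly over all problems.

By stability, there is $\xi>0$ such that the conclusions of the lemma hold for every $(G,\be)$ within Euclidean distance $\xi\sqrt n$ of $\mathcal G$. By the Gaussian isoperimetric inequality, this neighbourhood has probability at least $1-e^{-\xi^2n/2}$.
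\end{proof}

\subsection{Proof of Theorem~\ref{thm:oracle}}\label{app:oracle}

Write $\bb=\bb^*$. Throughout, $N$ is large in terms of $K$.

We use the following result on basis pursuit (\citealp{Woj}; \citealp[Theorem~11.9]{FR}). There are absolute constants $c_1,c_2,c_3,C>0$ such that the following holds. Let $G_1$ be an $n_1\times p$ standard Gaussian matrix with $p\ge c_2n_1$, and let $1\le d\le c_3n_1/\log(ep/n_1)$. With probability at least $1-5e^{-c_1n_1}$, for all $\bv b$ and $\bv w$, the minimizer of $\|\bv x\|_1$ subject to $G_1\bv x=G_1\bv b+\bv w$ satisfies
\begin{equation}\label{eq:bp}
\|\bv x-\bv b\|\le C d^{-1/2}\min_{\|\bv b'\|_0\le d}\|\bv b-\bv b'\|_1+Cn_1^{-1/2}\|\bv w\| .
\end{equation}

\bigskip\noindent
{\bf Step 1: basic constants}. Let $\bar r\ge1$ bound the risks of $\psi_1,\ldots,\psi_K$. Choose $B\ge1$ so that all these risks are at least $1-1/(8K)$ when $|\mu|\ge B$. Set
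\[
\omega=\min\Big\{\frac1{8K},\frac1{2Kc_2}\Big\},\qquad
\nu=\frac{\omega}{8K},\qquad
\kappa=\Big(1-\frac1{2K}\Big)^{1/2}.
\]
Choose $\gamma>0$ with $\gamma\le1/\{8K(\bar r+1)\}$ and $4\gamma\le c_3\omega/\log(2eK/\omega)$. Put $g=\lfloor\gamma N\rfloor$ and $L=\lceil1/\gamma\rceil$.

\bigskip\noindent
{\bf Step 2: one round with a deterministic set}. Fix $t$ and a set $A$ with $|A|\le(1-1/(2K))N$. Put $\bv b=\bb_{A^c}$ and $p=P-|A|$. Then $n\ge3N/(8K)$, $n\le p\le3K^2n$ and $p\ge c_2n_1$. Given $X_A$, the two blocks are independent Gaussian regression problems with coefficients $\bv b$ and noise level $\sigma$.

Let $\mathcal E(A,t)$ be the event that the following three statements hold.
\begin{enumerate}[label={(E\arabic*)}]
\item $\|\bv x^0-\bv b\|\le C_0(\sqrt N a_A+\sigma)$. Here $a_A$ is the $(2g+1)$th largest magnitude in $\bv b$, or zero if there is none, and $C_0$ depends only on $K$.
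\item The conclusions of Lemma~\ref{lem:se} hold for all $K^t$ sequences of denoisers, unless $\sigma+\|\bv x^0-\bv b\|=0$. In that exceptional case $\tau_{(0)}=0$ and $\bv x^0=\bv b$.
\item For each iterate $\bv x$ of each of these sequences, the vector $\hat\bb$ obtained by completing $\bv x$ with least squares on $A$ satisfies
\[
\sigma^2+\|\hat\bb-\bb\|^2\le(1+\nu)\frac{N}{N-|A|}\big(\sigma^2+\|\bv x-\bv b\|^2\big).
\]
\end{enumerate}

We claim that $\PP\{\mathcal E(A,t)\}\ge1-e^{-c(t)N}$, where $c(t)>0$ depends only on $K$ and $t$. For (E1), apply \eqref{eq:bp} with $d=2g$. The $\ell_1$ term is at most $Pa_A$, and the noise has norm at most $2\sigma\sqrt{n_1}$ with exponentially high probability. For (E2), apply Lemma~\ref{lem:se} conditionally on the first block.

For (E3), write $v^2=\sigma^2+\|\bv x-\bv b\|^2$ and assume $A\neq\emptyset$. The error on $A$ is the least squares fit of $\sigma\be-X_{A^c}(\bv x-\bv b)$ on $X_A$. Given $X_A$ and the two blocks, the projection of this vector on the range of $X_A$ is isotropic Gaussian with variance $v^2$. Hence the squared error on $A$ equals $v^2\boldsymbol\xi\T(X_A\T X_A)^{-1}\boldsymbol\xi$, where $\boldsymbol\xi$ is standard Gaussian and independent of $X_A$. This quadratic form is distributed as a ratio $\chi^2_{|A|}/\chi^2_{N-|A|+1}$ of independent variables. Since $N-|A|\ge N/(2K)$, chi-square concentration gives (E3).

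Since $\sigma\le\sqrt N\tau_K$, statements (E1) and \eqref{eq:a} imply
\begin{equation}\label{eq:start}
\tau_{(0)}\le C_1(a_A+\tau_K),
\end{equation}
where $C_1\ge1$ depends only on $K$. We set $H=2BC_1$.

\bigskip\noindent
{\bf Step 3: the remaining constants}. For $\theta\in(0,\infty]$, let $\cS_\theta=\{j:|\beta_j|>\theta\}$. Call a pair $(A,\theta)$ \emph{$\zeta$-regular} if
\[
|A\,\triangle\,\cS_\theta|\le\zeta N\qquad\text{and}\qquad\#\{j:\theta/H<|\beta_j|\le\theta\}\le\zeta N .
\]
The pair $(\emptyset,\infty)$ is regular for every $\zeta$. The sets $\cS_\theta$ are nested and deterministic. Therefore the sets $A$ that occur in $\zeta$-regular pairs form a deterministic family with at most $(P+1)(eK/\zeta)^{\zeta N}$ members.

We choose the constants backwards, starting from $\zeta_L=\gamma$. Given $\zeta_\ell$, choose in this order:
\begin{itemize}
\item integers $D_\ell,J_\ell\ge1$ with $2/D_\ell^2+K/J_\ell\le\zeta_\ell/2$;
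\item an integer $t_\ell$ with $2(4H)^{J_\ell}D_\ell C_1\kappa^{t_\ell}<1$;
\item a number $\zeta_{\ell-1}\in(0,\zeta_\ell/2]$ with $\zeta_{\ell-1}\log(eK/\zeta_{\ell-1})\le c(t_\ell)/2$.
\end{itemize}
By a union bound, the following event has probability at least $1-e^{-cN}$: for every $\ell\le L$, the event $\mathcal E(A,t_\ell)$ holds for all $A$ with $|A|\le(1-1/(2K))N$ that occur in a $\zeta_{\ell-1}$-regular pair. The rest of the proof is deterministic on this event.

\bigskip\noindent
{\bf Step 4: regularity is preserved}. Suppose round $\ell$ begins with a $\zeta_{\ell-1}$-regular pair $(A,\theta)$ and retains $\tau>0$. Let $\theta'$ be the chosen threshold and $A'$ the enlarged set. We show that $(A',\min\{\theta,\theta'\})$ is $\zeta_\ell$-regular.

Call $j\notin A$ exceptional if $|x_j-\beta_j|>D_\ell\tau$ or $|x_j|\in(\theta'/(2H),2\theta']$. By \eqref{eq:a}, $\|\bv x-\bv b\|^2\le2N\tau^2$, so there are at most $2N/D_\ell^2$ indices of the first kind. The $J_\ell$ candidate intervals are disjoint, so there are at most $P/J_\ell$ of the second kind. Thus the set $E$ of exceptional indices has at most $\zeta_\ell N/2$ elements.

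We have $D_\ell\tau\le\theta'/(2H)$. Hence every $j\notin A\cup E$ satisfies one of
\[
\big(j\in A'\text{ and }|\beta_j|>\theta'\big),\qquad\big(j\notin A'\text{ and }|\beta_j|\le\theta'/H\big).
\]
If $\theta'\ge\theta$, then $A'\,\triangle\,\cS_\theta\subseteq(A\,\triangle\,\cS_\theta)\cup E$, and the second regularity condition is unchanged. If $\theta'<\theta$, then both $A'\,\triangle\,\cS_{\theta'}$ and $\{j:\theta'/H<|\beta_j|\le\theta'\}$ are contained in $(A\setminus\cS_\theta)\cup E$. In both cases the claim follows from $\zeta_{\ell-1}\le\zeta_\ell/2$.

By induction, (E1)--(E3) hold in every round that is executed.

\bigskip\noindent
{\bf Step 5: some round reaches the oracle noise level}. We show that $\hat\tau\le\tau_K$. We may assume $\tau_K<\infty$. Suppose, on the contrary, that every executed round retains $\tau>\tau_K$. We prove by induction that each round begins with a level $\theta\ge H\tau_K$. This holds initially, since $\theta=\infty$.

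First, any level $\theta\ge H\tau_K$ with $0<\theta<\infty$ satisfies $\theta/B>\tau_K$. Definition~\ref{def:tau} at the scale $\theta/B$ then gives $(1-1/(8K))|\cS_\theta|\le(1-1/K)N$, and so
\begin{equation}\label{eq:size}
|\cS_\theta|\le\Big(1-\frac7{8K}\Big)N .
\end{equation}
This also holds for $\theta=\infty$. It follows that $|A|\le(1-1/(2K))N$, so the procedure does not stop early.

Next, let $\tau_K<u\le\theta/B$ with $u$ finite, and let $\psi$ attain $R_K(\bb/u)$. Each index in $\cS_\theta$ has risk at least $1-1/(8K)$ at this scale. Using $|\cS_\theta\setminus A|+|A\setminus\cS_\theta|\le\gamma N$ and $n\ge N-|\cS_\theta|-\gamma N-\omega N$, we get
\begin{align*}
\frac{\sigma^2}{u^2}+\sum_{j\notin A}r_\psi(\beta_j/u)
&\le\Big(1-\frac1K\Big)N-\Big(1-\frac1{8K}\Big)|\cS_\theta|+\bar r\gamma N\\
&\le n-\frac NK+\frac N{8K}+(\bar r+1)\gamma N+\omega N
\ \le\ \Big(1-\frac5{8K}\Big)n .
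\end{align*}
By \eqref{eq:b} and the greedy choice of the denoiser,
\begin{equation}\label{eq:contract}
\tau_K<\tau_{(i)}\le\theta/B\quad\Longrightarrow\quad\tau_{(i+1)}\le\kappa\tau_{(i)} .
\end{equation}

Let $a$ be the $(g+1)$th largest of the magnitudes $|\beta_j|$ with $j\notin\cS_\theta$, or zero if there is none. The second regularity condition gives $a\le\theta/H$. By the first, at most $2g$ magnitudes outside $A$ exceed $a$, so $a_A\le a$. Hence \eqref{eq:start} yields
\[
\tau_{(0)}\le C_1(a+\tau_K)\le2C_1\theta/H=\theta/B .
\]
All $\tau_{(i)}$ of the round exceed $\tau_K$ by assumption, so \eqref{eq:contract} applies at every iteration. The retained value thus satisfies $\tau\le C_1\kappa^{t_\ell}(a+\tau)$. Since $C_1\kappa^{t_\ell}\le1/2$, we get $\tau\le2C_1\kappa^{t_\ell}a$, and in particular $a>0$. By the choice of $t_\ell$,
\[
H\tau_K<H\tau\le\theta'\le(4H)^{J_\ell}D_\ell\tau<a\le\theta .
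\]
The new level is therefore $\theta'$, and it exceeds $H\tau_K$. This completes the induction.

Moreover, $\theta'<a$ means that $\cS_{\theta'}$ has at least $g+1>\gamma N$ more elements than $\cS_\theta$. After $L$ rounds the set has more than $N$ elements, which contradicts \eqref{eq:size}. Thus $\hat\tau\le\tau_K$.

\bigskip\noindent
{\bf Step 6: conclusion}. Consider the round that provides the output. We have $n/(N-|A|)\le1-n_1/N\le1-\omega/2$. By (E3) and \eqref{eq:a},
\[
\sigma^2+\|\hat\bb_K-\bb\|^2\le(1+\nu)^2(1-\omega/2)N\hat\tau^2\le N\tau_K^2 .
\]
In the exceptional case of (E2), the left side is zero. This proves \eqref{eq:oracle}.

Finally, $\|\hat{\bv z}\|=\|\bv z\|$, and $\be\T\hat{\bv z}$ is the inner product of $\bv z$ with the standardized noise of the second block. So \eqref{eq:c}, $\hat\tau\le\tau_K$ and $\nu\le K^{-2}$ give \eqref{eq:corr}. \qed

\subsection{Proof of Theorem~\ref{thm:rule}}

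If $\beta_j^*=0$, then $X_j$ is independent of $\bv Y$ and of the other columns $X_{-j}$. Given these, $T_j$ is standard Gaussian or zero. Hence $\PP(j\in\hat\cS_K)\le\alpha/P$, and (i) follows by summation.

For (ii), put
\[
\sigma_j^2=\sigma^2+\beta_j^{*2},\qquad
\be'=\frac{\beta_j^*X_j+\sigma\be}{\sigma_j},\qquad
\be''=\frac{\sigma X_j-\beta_j^*\be}{\sigma_j}.
\]
The vectors $\be'$ and $\be''$ are independent, standard Gaussian and independent of $X_{-j}$. Moreover, $\bv Y=X_{-j}\bb^*_{-j}+\sigma_j\be'$ is again a model of the form \eqref{eq:model}.

Let $u=\max\{\tau_K,|\beta_j^*|\sqrt{2K/N}\}$. For $\tau>u$,
\[
\frac{\sigma_j^2}{\tau^2}+R_{2K}(\bb^*_{-j}/\tau)\le\frac{\sigma^2}{\tau^2}+R_K(\bb^*/\tau)+\frac N{2K}\le\Big(1-\frac1{2K}\Big)N .
\]
Hence $\tau_{2K}(\bb^*_{-j},\sigma_j)\le u$. Also $\sigma_j/u\ge\min\{\sigma/\tau_K,\sqrt{N/(2K)}\}\ge\sqrt N/K$. By \eqref{eq:corr} at order $2K$, with probability at least $1-e^{-cN}$,
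\[
\frac{\be'{}\T\hat{\bv z}_j}{\|\hat{\bv z}_j\|}\ge\frac{\sigma_j}u-\frac{\sqrt N}{4K^2}\ge\Big(1-\frac1K\Big)\frac{\sigma_j}u .
\]
Now $X_j=(\beta_j^*\be'+\sigma\be'')/\sigma_j$, and $\hat{\bv z}_j$ is a function of $(X_{-j},\be')$. Given $(X_{-j},\be')$ in the event above, $T_j$ is Gaussian with variance at most one. Its mean has absolute value at least $(1-1/K)|\beta_j^*|/u=\mu_j$. The Gaussian tail bound concludes. \qed

\subsection{Proof of Theorem~\ref{thm:exact}}

Note that $q\le\delta^*<\delta$. We apply Lemma~\ref{lem:limit} with $u_P=(1+\eta/2)\sigma/\sqrt{N-s^*}$, so that $w<\delta-q$.

If $w=0$, then $w+m(F)\le\delta^*<\delta$. If $w>0$, then $\tau_P=O(\sigma/\sqrt P)$, and all nonzero entries of $\bb^*/\tau_P$ tend to infinity in absolute value. In that case $m(F)=q$, and again $w+m(F)<\delta$.

Hence, for all large $K$ and then all large $P$, we have $\tau_K\le u_P\le K\sigma/\sqrt N$. Theorem~\ref{thm:rule}(ii) applies, and for some $\eta'>0$,
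\[
\mu_j\ge(1+2\eta')\big(\sqrt{2\log P}+\sqrt{2\log s^*}\big)\qquad(j\in\cS^*).
\]
Since $\lambda\le\sqrt{2\log(P/\alpha)}=(1+o(1))\sqrt{2\log P}$, we get $\mu_j-\lambda\ge\sqrt{2\log s^*}+\eta'\sqrt{2\log P}$ for large $P$. Therefore
\[
\PP(\hat\cS_K\not\supseteq\cS^*)\le P^{-\eta'^2}+Pe^{-cN}\to0 .
\]
Theorem~\ref{thm:rule}(i) gives the second claim. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Assume $\sigma=1$. Let $s'=\lfloor s^*/\log P\rfloor$ and $\cS_0=\{1,\ldots,s^*-s'\}$. Consider the following prior. For $j\in\cS_0$, the coefficients are independent ${\rm N}(0,\Lambda^{2j})$ variables. The coefficients equal $b$ on a uniformly chosen set $V$ of $s'$ indices outside $\cS_0$, and zero elsewhere.

As $\Lambda\to\infty$ with $N$ and $P$ fixed, the prior probability of $\mathcal B(b)$ tends to one. It therefore suffices to bound the probability of success of the Bayes rule, which is the posterior mode of $V$.

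Given $X$ and $V$, the vector $\boldsymbol\xi=\bv Y-bX\bv 1_V$ is centred Gaussian with a covariance $\Sigma_\Lambda$ that does not depend on $V$. Replacing $j\in V$ by $k\notin V\cup\cS_0$ strictly increases the posterior if
\[
(X_k-X_j)\T\Sigma_\Lambda^{-1}\boldsymbol\xi>\frac b2(X_k-X_j)\T\Sigma_\Lambda^{-1}(X_k-X_j).
\]
As $\Lambda\to\infty$, the matrix $\Sigma_\Lambda^{-1}$ tends to the projection $\Pi$ on the orthogonal complement of the range of $X_{\cS_0}$. Given $X$, the vector $\Sigma_\Lambda^{-1}\boldsymbol\xi$ tends in law to $\Pi\be$. Hence the limiting probability that the Bayes rule fails is at least the probability that, for some such $j$ and $k$,
\begin{equation}\label{eq:swap}
Z_k-Z_j>\frac{b\,\|\Pi(X_k-X_j)\|^2}{2\|\Pi\be\|},\qquad Z_i:=\frac{X_i\T\Pi\be}{\|\Pi\be\|}.
\end{equation}

Now let $P\to\infty$. The rank of $\Pi$ is $(1+o(1))(N-s^*)$. By chi-square concentration, the right side of \eqref{eq:swap} is $(1+o_{\PP}(1))\,b\sqrt{N-s^*}$, uniformly in $j$ and $k$.

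The variables $Z_i$ with $i\notin\cS_0$ are independent and standard Gaussian, and $\log s'\sim\log s^*$. The largest value of the left side is thus $(1+o_{\PP}(1))(\sqrt{2\log P}+\sqrt{2\log s^*})$. Since $b=(1-\eta)b^*$, inequality \eqref{eq:swap} holds for some pair with probability tending to one. \qed

\end{document}
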